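\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\gp}{\mathrm{gp}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title{Logarithmic curve counts and mirror families: convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The punctured Gromov--Witten invariants that define the Gross--Siebert mirror algebra of a normal crossing pair grow at most exponentially in the degree and the contact orders. It follows that the intrinsic mirror of any projective degeneration of Calabi--Yau manifolds is the formal completion of an analytic family of complex projective schemes.
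\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves that the mirror families which Gross and Siebert \cite{GS} attach to degenerations of Calabi--Yau manifolds converge. The proof is an exponential bound for counts of rational curves relative to a normal crossing divisor.

Let $X$ be a smooth projective variety with a simple normal crossing divisor $D=D_1+\dots+D_k$. By Parker's compactness theorem \cite{Parker}, holomorphic curves in the explosion of $(X,D)$ with bounded energy, genus and number of punctures form a compact moduli stack. The algebraic counterpart of this theorem is the properness of the stack of stable logarithmic maps \cite{Chen,AC,GSlog}. Compactness yields a number in each degree, but gives no control of the growth of these numbers. Anything built from all of them at once is therefore a formal power series.

The most prominent such construction is the mirror algebra of \cite{GS}. It has a basis of theta functions $\vartheta_p$, indexed by contact orders $p\in\NN^k$, and its product is
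\begin{equation}\label{product}
\vartheta_p\,\vartheta_q=\sum_{r}\sum_A N^A_{pqr}\,t^A\,\vartheta_r .
\end{equation}
The number $N^A_{pqr}$ is a virtual count of rational curves in the class $A$ with three marked points. These have contact orders $p$, $q$ and $-r$, and the last is sent to a fixed point. When $D$ is the central fibre of a degeneration of Calabi--Yau manifolds, the algebra is graded and its $\Proj$ is the mirror family. The base of this family is a formal scheme, so the construction by itself supplies no complex fibre except the most degenerate one.

We shall show that for a very ample divisor $H$ there is a constant $K$ so that
\begin{equation}\label{main}
|N^A_{pqr}|\le K^{\,1+H\cdot A+|p|+|q|}.
\end{equation}
All the coefficients of \eqref{product} therefore converge on one neighbourhood of the large radius limit, and the formal mirror of a degeneration is the completion of a flat projective family over a complex analytic base. The precise statements are Theorems \ref{bound} and \ref{mirror}. The same argument shows that the genus zero logarithmic Gromov--Witten potential of any pair $(X,D)$ converges.

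\

Section \ref{sections} describes the moduli spaces in terms of logarithmic sections of line bundles. In section \ref{ambient section}, we embed $X$ in a vector bundle $Y$ over a product of projective spaces. Negative contact orders force curves to lie inside $D$, so the moduli space of punctured curves in $Y$ may have many components, with multiplicities. Proposition \ref{ambient} allows us to avoid examining them. It identifies this moduli space with a Cartier divisor in a larger space, whose general point is an explicit list of polynomials in one variable.

Section \ref{marking section} marks the points where a curve of degree $d$ meets a fixed number $\kappa$ of hyperplanes. This passes to a cover of degree $(d!)^\kappa$. For $\kappa$ large, the equations of $X$ can be tested at the marked points alone, even on the most degenerate curves, and the obstruction bundle becomes a difference of globally generated bundles.

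Section \ref{estimates section} contains the estimates that turn this positivity into a count of isolated solutions of polynomial equations. If $m=3+d+|p|+|q|$, then B\'ezout's theorem bounds the count by $K^m m^{\kappa d}$. Division by $(d!)^\kappa$ leaves an exponential. Section \ref{convergence section} assembles the proof and draws the consequences for mirror families.

\

Our results have the following limits. They concern genus zero, and they use the algebraic definition of the invariants; no comparison with invariants of exploded manifolds is used. We say nothing about the singularities of the fibres of the mirror. If $D$ is not a fibre and supports no suitable nef divisor, then the sum over $r$ in \eqref{product} can be infinite. In that case we obtain a ring of convergent series (Remark \ref{general}), but we do not prove that it is the local ring of an analytic space.

\

Convergence of mirror families was known in special situations. Ruddat and Siebert \cite{RS} used period integrals to prove that the toric degenerations built from affine manifolds with simple singularities are analytic. For the positive surfaces of Gross, Hacking and Keel \cite{GHK}, and the affine varieties of Keel and Yu \cite{KY}, the sums in \eqref{product} are finite. For invariants without boundary, exponential growth is the subject of a conjecture of Zinger \cite{Zinger}; see \cite{Iritani} for targets with torus actions. The closest work in method is that of McLean \cite{McLean}, who bounds the genus zero invariants of a projective variety by comparison with projective space. I know of no earlier growth estimate for the logarithmic or punctured invariants of a general pair.

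Several of our tools are borrowed. Writing a virtual class with Segre classes goes back to Siebert \cite{Siebert}. Rigidifying stable maps with hyperplanes is a device of Fulton and Pandharipande \cite{FP}, and Lemma \ref{points} is a crude form of the truncated second main theorem for function fields (compare \cite{BM}). Lemma \ref{vogel} is a version of the St\"uckrad--Vogel algorithm, whose relation to Segre classes is due to van Gastel \cite{vG}. Proposition \ref{ambient} is in the spirit of Ranganathan's description \cite{Ran} of rational logarithmic curves in toric varieties.

\

Here are some situations to which the results apply.
\begin{itemize}
\item Take any projective family over a curve whose general fibre is smooth with numerically trivial canonical class, and choose a special fibre. After resolving singularities and blowing up strata, it satisfies the hypotheses of Theorem \ref{mirror}(3). We need no toric, semistability or simplicity assumption.
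\item If $(X,D)$ is log Calabi--Yau and some $\sum w_jD_j$ with all $w_j>0$ is nef, then the mirror is cut out by finitely many polynomial equations with holomorphic coefficients. A rational elliptic surface with a fibre of type $I_n$, $n\ge3$, is an example.
\item Corollary \ref{potential} applies to every pair $(X,D)$, with no condition on $K_X+D$.
\end{itemize}

\section{Logarithmic sections}\label{sections}

This section fixes our description of the moduli spaces, and states what we use from their construction.

Let $X$ be a smooth complex projective variety, and let $D_1,\dots,D_k$ be smooth divisors with normal crossings, defined by sections $s_j$ of $\cO(D_j)$. Give $X$ the divisorial log structure, and denote its logarithmic tangent bundle by $\Theta_X$. Fix a very ample divisor $H$ so that each $H+D_j$ is very ample. The degree of a curve in $X$ means its $H$-degree, and $|p|$ means $\sum_jp_j$.

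All log schemes are fine and saturated. Chow groups have rational coefficients. Our reference for intersection theory is \cite{Fulton}, as extended to Deligne--Mumford stacks in \cite{Vistoli}.

\begin{defn}
Let $L$ be a line bundle on a log scheme $S$. A logarithmic section of $L$ is a section of the $\cM_S^{\gp}$-torsor induced from the $\cO_S^\times$-torsor of generators of $L$. Locally it has the form $\mu e$, with $\mu\in\cM_S^{\gp}$ and $e$ a generator of $L$. Its order is the image of $\mu$ in $\overline{\cM}_S^{\gp}$. It is regular if $\mu\in\cM_S$, and its underlying section is then $e$ times the image of $\mu$ in $\cO_S$.
\end{defn}

Each section $\alpha$ of $\overline{\cM}_S^{\gp}$ determines a line bundle $\cO(\alpha)$. Logarithmic sections of $L$ with order $\alpha$ are the same as isomorphisms $\cO(\alpha)\to L$. A log map to $X$ is a map of schemes $f$, together with a regular logarithmic section of each $f^*\cO(D_j)$ whose underlying section is $f^*s_j$.

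Let $\pi:C\to S$ be a log curve with marked points $x_i$, and let $y$ be a logarithmic section of a line bundle $L$ on $C$. The order of $y$ is a piecewise linear function on the dual graph of each geometric fibre. It has a value in $\overline{\cM}_S^{\gp}$ at each vertex, and an integer slope along each edge and leg. The degree of $L$ on a component is the sum of the slopes leaving the corresponding vertex.

The slope $c_i$ along the $i$th leg is the \emph{contact order} of $y$ at $x_i$. The section $y$ is regular away from the marked points with $c_i<0$ exactly when all values at vertices lie in $\overline{\cM}_S$. If $\zeta$ is a local coordinate vanishing at $x_i$, then restricting $y\,\zeta^{-c_i}(d\zeta)^{c_i}$ to $x_i$ gives a logarithmic section of $x_i^*L\otimes(T^*_{x_i})^{c_i}$ over $S$. This is the \emph{leading coefficient} of $y$ at $x_i$. Its order is the value at the vertex carrying $x_i$.

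\begin{lemma}\label{unique section}
Suppose that $C$ has genus zero, and that integers $c_i$ sum to the degree of $L$. Then $L$ has a unique logarithmic section with contact orders $c_i$ and with a prescribed leading coefficient at one chosen marked point.
\end{lemma}

\begin{proof}
The dual graphs are trees, so the $c_i$ and the degrees of $L$ on components determine the slope of every edge. The leading coefficient prescribes the value at one vertex. This determines the order $\alpha$, compatibly with generization. The line bundle $L\otimes\cO(-\alpha)$ has degree zero on every component of every fibre, so it is pulled back from $S$. The leading coefficient is a trivialization of it along one section, and this extends uniquely to $C$.
\end{proof}

We shall treat two kinds of counting problem together. Each involves a degree $d\geq0$ and the following further data.
\begin{description}
\item[(L)] A number $n\ge3$ and contact orders $c_1,\dots,c_n\in\NN^k$. In this case let $o$ be the empty divisor, and put $m=n+d$.
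\item[(M)] Vectors $p,q,r\in\NN^k$, a point $z\in X$ which lies on $D_j$ exactly when $r_j>0$, and generators $z_j$ of the fibres $\cO(D_j)_z$, with $z_j=s_j(z)$ when $r_j=0$. In this case $n=3$ and $(c_1,c_2,c_3)=(p,q,-r)$. Write $x_\out$ for $x_3$, let $o$ be the divisor $x_\out$, and put $m=3+d+|p|+|q|$.
\end{description}

\begin{defn}\label{curve}
A curve in $X$ over a log scheme $S$ consists of a genus zero log curve $C\to S$ with $n$ marked points, a stable map $f:C\to X$ of degree $d$, and logarithmic sections $y_j$ of $f^*\cO(D_j)$ with contact orders $c_{ij}$. On $C\setminus o$, each $y_j$ must be regular with underlying section $f^*s_j$.

In case (M), the data also include a regular logarithmic section $\tau$ of the tangent line $T_{x_\out}$, whose underlying section is zero. We require that $f\circ x_\out=z$, and that the leading coefficient of $y_j$ at $x_\out$ is $z_j\tau^{r_j}$.
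\end{defn}

In case (L) these are the stable logarithmic maps of \cite{Chen,AC,GSlog}.

In case (M), this is the moduli problem $\mathcal M(X,\beta,z)$ of \cite[Section 3]{GS}, taken over all curve classes of degree $d$. The dictionary is as follows. Each $y_j$ with $r_j>0$ is divisible by $\tau$ near $x_\out$. As the underlying section of $\tau$ is zero, the $y_j$ generate a puncturing of $C$ at $x_\out$, and $(f,y)$ is a prestable punctured map in the sense of \cite{ACGS}. The pair $(T_{x_\out},\tau)$ is a map from $S$ to the stack $B\mathbb G_m^\dagger$ of \cite{GS}. The evaluation space of \cite{GS} records $f\circ x_\out$, the cotangent line at $x_\out$ and the leading coefficients. The last sentence of Definition \ref{curve} is therefore the fibre product over the evaluation space by which the point condition is imposed there.

\begin{thm}[\cite{Chen,AC,GSlog,AW} for (L), and \cite{ACGS,GS} for (M)]\label{foundations}
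Curves in $X$ are represented by a proper Deligne--Mumford stack $Z$ with a log structure. Forgetting $f$, while retaining the line bundles $f^*\cO(D_j)$, the $y_j$ and $\tau$, defines a strict morphism from $Z$ to an algebraic stack $\mathfrak M$ of pure dimension. The stack $\mathfrak M$ does not depend on $X$. The morphism has a perfect obstruction theory with tangent complex
\[R\pi_*\big(f^*\Theta_X(-o)\big).\]
\end{thm}

The virtual class $[Z]^{\vir}$ is the virtual pullback of $[\mathfrak M]$. In case (L), let $\gamma_i$ be a homogeneous cohomology class on the stratum $\bigcap_{c_{ij}>0}D_j$. The logarithmic invariant $\langle\gamma_1,\dots,\gamma_n\rangle_{A,c}$ is the integral of $\prod\ev_i^*\gamma_i$ over the part of $[Z]^{\vir}$ in the curve class $A$. In case (M), $N^A_{pqr}$ is the degree of the part of $[Z]^{\vir}$ in the class $A$. It is independent of $z$ and the $z_j$. Integrals of the wrong degree are zero.

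For a curve in the class $A$, the sum of the contact orders is the degree of $f^*\cO(D_j)$:
\begin{equation}\label{balance}
\sum_i c_{ij}=D_j\cdot A .
\end{equation}

From now on we assume that $Z$ is nonempty. The letter $K$ denotes constants which may change from line to line. They depend on $(X,D,H)$ and, in case (L), on a fixed finite set containing the classes $\gamma_i$. They do not depend on $d$, $n$, the contact orders or $z$.

\section{An ambient moduli space}\label{ambient section}

In this section we place $Z$ inside a space of curves which can be written down explicitly, and express $[Z]^{\vir}$ in terms of this embedding.

The linear systems of $H,H+D_1,\dots,H+D_k$ embed $X$ in $P=(\PP^\nu)^{k+1}$, for some $\nu\ge2$. Number the factors from $0$ to $k$, and let $H_j$ be their hyperplane bundles. The line bundle $L_j=H_j\otimes H_0^{-1}$ restricts to $\cO(D_j)$. Let $Y$ be the total space of $\bigoplus_{j=1}^kL_j$, with the log structure given by the zero loci of its $k$ tautological sections. The sections $s_j$ define a strict closed embedding of $X$ in $Y$. Its normal bundle $V$ fits into the exact sequence
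\begin{equation}\label{normal}
0\longrightarrow\Theta_X\longrightarrow\Theta_Y|_X\longrightarrow V\longrightarrow0 .
\end{equation}
The vector fields of the action of $GL_{\nu+1}^{k+1}\times\mathbb G_m^k$ generate $\Theta_Y$. So $\Theta_Y$ and $V$ are globally generated.

Choose a locally closed embedding $\iota$ of $Y$ in a projective space $\PP$. After composing with a Veronese embedding, we may assume that $X$ is the zero scheme in $Y$ of linear forms $F_1,\dots,F_b$. The line bundle $G=\iota^*\cO(1)$ is pulled back from $P$, and we use the same letter for the bundle on $P$. The coordinates of $\iota$ are fixed polynomials in the homogeneous coordinates of $P$ and the fibre coordinates of $Y$. The differentials of the $F_l$ give an exact sequence of globally generated bundles on $X$,
\begin{equation}\label{VG}
0\longrightarrow V\longrightarrow G^{\oplus b}\longrightarrow V'\longrightarrow0 .
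\end{equation}
Choose an integer $\lambda$ so that every curve $A$ in $X$ satisfies
\begin{equation}\label{lambda}
b\,G\cdot A\le\lambda\,H\cdot A\quad\text{and}\quad H_j\cdot A\le\lambda\,H\cdot A\ \text{ for all }j .
\end{equation}
By \eqref{balance}, curves in $Z$ have degree $d_0=d$ against $H_0$, and $d_j=d+\sum_ic_{ij}$ against $H_j$. Note that $0\le d_j\le\lambda d$. In case (M) we also have $r_j\le p_j+q_j+d$.

We shall repeatedly use the following fact, which is proved by removing one end component at a time.
\begin{quote}
$(*)$ \ Let $F$ be a vector bundle on a nodal curve of genus zero, which on each component is a sum of line bundles of nonnegative degree. Then $H^1(F)=0$, and $H^1(F(-x))=0$ for each smooth point $x$.
\end{quote}

Let $M$ be the stack of $n$-pointed genus zero stable maps $\varphi$ to $P$ with degrees $(d_0,\dots,d_k)$. In case (M), we also require $\varphi(x_\out)=z$. Definition \ref{curve} makes sense with $Y$ in place of $X$, using these degrees.

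\begin{prop}\label{ambient}
There is a reduced Deligne--Mumford stack $\cW$ of pure dimension, with an affine morphism to $M$, which has the following properties.
\begin{enumerate}
\item Over $\cW$, the map $\varphi$ lifts to a map $f:C\setminus o\to Y$.
\item In case (L), the stack of curves in $Y$ is $\cW_0:=\cW$. In case (M), it is the Cartier divisor $\cW_0\subset\cW$ defined by a section $\tau$ of $T_{x_\out}$.
\item A dense open subset $\cW^\circ$ of $\cW$ is an open subset of an affine space of dimension at most $Km$. Over it, $C=\PP^1$ with coordinate $\zeta$, and the $j$th component of $\varphi$ is a vector $u_j(\zeta)$ of polynomials of degree $d_j$.
\begin{description}
\item[(L)] The points $x_1,x_2,x_3$ are $0,1,2$, and one leading coefficient of each $u_j$ is $1$. The coordinates on $\cW^\circ$ are the other coefficients, the points $x_4,\dots,x_n$, and numbers $\tau_1,\dots,\tau_k$. The fibre coordinates of $f$ are
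\[y_j=\tau_j\prod_i(\zeta-x_i)^{c_{ij}}.\]
\item[(M)] The points $x_1,x_2,x_\out$ are $0,1,\infty$, and the leading coefficients of the $u_j$ are fixed homogeneous coordinates of $z$. The coordinates on $\cW^\circ$ are the other coefficients and a number $\tau$. The fibre coordinates of $f$ are
\[y_j=z_j\,\tau^{r_j}\,\zeta^{p_j}(\zeta-1)^{q_j}.\]
\end{description}
\end{enumerate}
\end{prop}

\begin{proof}
By $(*)$, $M$ is smooth over the stack of prestable curves. So $M$ is smooth, and the singular curves form a normal crossing divisor. With the associated log structure, $M$ represents log curves equipped with a stable map $\varphi$ as above.

In case (M), let $\mathcal T\to M$ be the total space of $T_{x_\out}$. In case (L), let it be the total space of $\bigoplus_jx_1^*\varphi^*L_j\otimes(T^*_{x_1})^{c_{1j}}$. Add the zero loci of the tautological sections to the log structure. A lift from $M$ to $\mathcal T$ is then a regular logarithmic section of each of these line bundles.

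Over $\mathcal T$, Lemma \ref{unique section} provides a logarithmic section $y_j$ of $\varphi^*L_j$ with contact orders $c_{ij}$. In case (L), we prescribe its leading coefficient at $x_1$ to be the $j$th tautological section. In case (M), we prescribe its leading coefficient at $x_\out$ to be $z_j\tau^{r_j}$, where $\tau$ is the tautological section. Define $\cW$ to be the subfunctor of $\mathcal T$, on log schemes, where all the $y_j$ are regular on $C\setminus o$.

\'Etale locally, $\mathcal T$ has a smooth strict morphism to $\Spec\CC[\NN^a]$, whose coordinates are the smoothing parameters of the nodes and the tautological sections. The values of the orders of the $y_j$ at the vertices are finitely many elements of $\mathbb Z^a$. A map $S\to\mathcal T$ belongs to $\cW$ exactly when it takes these elements into $\overline{\cM}_S$. Let $\Sigma\subset\mathbb Z^a$ be the saturation of the monoid generated by them and $\NN^a$. Then locally
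\[\cW=\mathcal T\times_{\Spec\CC[\NN^a]}\Spec\CC[\Sigma].\]
So $\cW$ is affine over $\mathcal T$, and locally smooth over a toric variety. In particular it is reduced. Its locus of trivial log structure is dense, and maps isomorphically to the corresponding locus of $\mathcal T$. There $C$ is smooth and the $y_j$ are ordinary rational sections with known divisors, which gives (3). The underlying sections of the $y_j$ give (1).

It remains to prove (2). The fibres of $Y\to P$ are affine, so a map to $Y$ is stable exactly when its projection to $P$ is. A curve in $Y$ therefore gives a point of $\mathcal T$. By the uniqueness in Lemma \ref{unique section}, its sections $y_j$ are the ones constructed above, so this point lies in $\cW$. In case (L) this construction is clearly invertible.

In case (M), the point lies in the zero scheme $\cW_0$ of the underlying section of $\tau$. Conversely, consider a point of $\cW_0$. If $r_j=0$, then $y_j$ is an ordinary nonvanishing section near $x_\out$, with value $z_j$. If $r_j>0$, then $y_j$ is divisible by $\tau$ near $x_\out$, so its underlying section is zero there. Thus $f$ extends over $x_\out$ and sends it to $z$, and we obtain a curve in $Y$. Finally, $\cW_0$ is a Cartier divisor because $\cW$ is reduced and $\tau$ is nonzero on $\cW^\circ$.
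\end{proof}

In case (M), let $\theta$ be the section of $\omega_C(x_1+x_2)$ with residues $1$ and $-1$. Pairing $\theta$ with $\tau$ at $x_\out$ gives a regular function $\theta(\tau)$ on $\cW$. On $\cW^\circ$ this function is the coordinate $\tau$, and on $\cW$ its divisor satisfies
\begin{equation}\label{theta}
[\cW_0]\le\operatorname{div}\theta(\tau).
\end{equation}

\begin{lemma}\label{virtual}
The stack $Z$ is the zero scheme in $\cW_0$ of the section $(f^*F_l)_l$ of the vector bundle $\pi_*(f^*G(-o))^{\oplus b}$. The sheaf $E=\pi_*(f^*V(-o))$ is a vector bundle on $Z$, and $[Z]^{\vir}$ is the component of
\[c(E)\cap s(Z,\cW_0)\]
in the virtual dimension.
\end{lemma}

\begin{proof}
By $(*)$, both pushforwards are vector bundles compatible with base change. The $f^*F_l$ vanish along $o$ because $z\in X$. As $X\to Y$ is strict, a curve in $X$ is a curve in $Y$ on which every $f^*F_l$ vanishes. This proves the first assertion.

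By $(*)$ we also have $H^1(f^*\Theta_Y(-o))=0$. So $\cW_0$ is smooth over $\mathfrak M$, and the pullback of $[\mathfrak M]$ is $[\cW_0]$. The sequence \eqref{normal} relates the obstruction theories of $Z$ and $\cW_0$ over $\mathfrak M$, and leaves $E$ as an obstruction bundle for $Z\to\cW_0$. By functoriality of virtual pullbacks \cite{Manolache}, $[Z]^{\vir}$ is the intersection of the normal cone of $Z$ in $\cW_0$ with the zero section of $E$. This intersection is given by the stated formula \cite[Proposition 6.1(a)]{Fulton}.
\end{proof}

\section{Marked points from hyperplanes}\label{marking section}

The bundle $E$ has no useful positivity. In this section we add marked points, in number proportional to $d$, so that $E$ becomes a difference of globally generated bundles.

Put $\kappa=\nu^2(\lambda+3)+2\nu$. Choose hyperplanes $\ell_1,\dots,\ell_\kappa$ in the zeroth factor $\PP^\nu$ of $P$, so that no point lies on more than $\nu$ of them. In case (M), choose them to miss the image of $z$.

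\begin{lemma}\label{points}
Let $\psi:\PP^1\to\PP^\nu$ have degree $\delta>0$. Let $S$ be the set of points which $\psi$ sends into some $\ell_a$ that does not contain the image of $\psi$. Then $|S|\ge\lambda\delta+2$.
\end{lemma}

\begin{proof}
Suppose that the image spans a subspace of dimension $\nu'\le\nu$. Let $w_x$ be the ramification weight at $x$ of the linear series defining $\psi$. The Pl\"ucker formula gives
\[\sum_xw_x=(\nu'+1)(\delta-\nu')\le(\nu+1)\delta .\]
A nonzero member of the series vanishes at $x$ to order at most $\nu+w_x$. At least $\kappa-\nu$ of our hyperplanes do not contain the image, and at most $\nu$ pass through any $\psi(x)$. Counting intersections with multiplicity gives
\[(\kappa-\nu)\delta\le\sum_{x\in S}\nu(\nu+w_x)\le\nu^2|S|+\nu(\nu+1)\delta .\]
Therefore $|S|\ge(\lambda+2)\delta$.
\end{proof}

Shrink $\cW^\circ$ so that over it each polynomial $\ell_a(u_0(\zeta))$ has $d$ roots, and so that these $\kappa d$ roots are distinct from one another and from the marked points. Ordering the roots of each polynomial gives an \'etale cover $W^\circ\to\cW^\circ$ of degree $(d!)^\kappa$. Regard the roots as new marked points $x_{n+1},\dots,x_{n+\kappa d}$.

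Let $M'$ be the stack of stable maps to $P$ with these extra markings, so that forgetting them gives a proper map $M'\to M$. Let $\widetilde\cW$ be the closure of $W^\circ$ in $\cW\times_MM'$. The map $\rho:\widetilde\cW\to\cW$ is proper. Write $\widetilde\cW_0=\rho^{-1}\cW_0$ and $\widetilde Z=\rho^{-1}Z$. The projection formula gives $\rho_*[\widetilde\cW_0]=(d!)^\kappa[\cW_0]$. Segre classes are compatible with proper pushforward \cite[Lemma 4.2 and Proposition 4.2(a)]{Fulton}, so
\begin{equation}\label{push}
\rho_*\,s(\widetilde Z,\widetilde\cW_0)=(d!)^\kappa\,s(Z,\cW_0).
\end{equation}

Over $\widetilde\cW$ we use the curve with $n+\kappa d$ markings. It maps to the old curve by contracting trees of rational curves, which does not affect the cohomology of bundles pulled back from the old curve. In case (M), the new points lie over the $\ell_a$, so they stay away from $x_\out$, and the contraction is an isomorphism near $x_\out$.

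Let $\mathcal I$ index all the marked points other than $x_\out$. For $i\in\mathcal I$ we have a morphism
\[\ev_i=f\circ x_i:\widetilde\cW\longrightarrow Y .\]
Write $\mathbf x$ for the sum of all $n+\kappa d$ marked points, and $\omega_{\log}=\omega_C(\mathbf x)$. Let $U\subset\widetilde\cW$ be the locus where the marked curve is stable, and where
\[0\le\deg\varphi^*G\le\deg\omega_{\log}\]
on every component. These degrees add when a node is smoothed, so $U$ is open. Stable marked curves of genus zero have no automorphisms. As $\cW$ is affine over $M$, and $M'$ has a projective coarse space, $U$ is a quasi-projective scheme.

\begin{lemma}\label{evaluation}
The scheme $U$ contains $\widetilde Z$ and $W^\circ$, and has the following properties.
\begin{enumerate}
\item On $U$ there is an exact sequence of vector bundles
\[0\longrightarrow\pi_*(\varphi^*G(-o))\longrightarrow\bigoplus_{i\in\mathcal I}\ev_i^*G\longrightarrow\cQ\longrightarrow0,\]
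and $\cQ$ has positive rank.
\item $\widetilde Z$ is the zero scheme in $U\cap\widetilde\cW_0$ of the sections $\ev_i^*F_l$, for $i\in\mathcal I$ and $l\le b$.
\item On $\widetilde Z$ there are globally generated bundles $\cQ_V$ and $\cQ_{V'}$, and exact sequences
\[0\to\rho^*E\to\bigoplus_{i\in\mathcal I}\ev_i^*V\to\cQ_V\to0,\qquad
0\to\cQ_V\to\cQ^{\oplus b}\to\cQ_{V'}\to0 .\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a curve over a point of $\widetilde Z$. We claim that on each component $C_0$,
\begin{equation}\label{ample}
\deg\omega_{\log}\ge1\quad\text{and}\quad\deg\omega_{\log}\ge\lambda\deg f^*H .
\end{equation}
If $C_0$ is contracted, this is the stability of the map. Otherwise its image in the zeroth factor is not a point, because that factor embeds $X$.

Let $x\in C_0$ belong to the set $S$ of Lemma \ref{points}, and suppose that $x$ is neither a node nor a marked point. The equation of some $\ell_a$ has an isolated zero at $x$. Our curve is a limit of curves over $W^\circ$, and by Hurwitz's theorem these curves meet $\ell_a$ at points tending to $x$. All such points are marked, so $x$ is marked, which is a contradiction. Thus $S$ consists of special points, and \eqref{ample} follows from Lemma \ref{points}.

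By \eqref{lambda} and \eqref{ample}, $\widetilde Z\subset U$. Summing over components shows that the total degree $e$ of $\varphi^*G$ satisfies $0\le e\le n+\kappa d-2$, so $W^\circ\subset U$.

Let $F$ be a bundle on the curve which on each component is a sum of line bundles with degrees between $0$ and $\deg\omega_{\log}$. By $(*)$, we have $H^1(F(-o))=0$. By $(*)$ and Serre duality,
\[H^0(F(-\mathbf x))=H^1(\omega_{\log}\otimes F^\vee)^\vee=0 .\]
For a family of such bundles we therefore get an exact sequence of vector bundles
\[0\longrightarrow\pi_*(F(-o))\longrightarrow\bigoplus_{i\in\mathcal I}x_i^*F\longrightarrow R^1\pi_*(F(-\mathbf x))\longrightarrow0 .\]
Taking $F=\varphi^*G$ proves (1); the rank of $\cQ$ is $n+\kappa d-e-1\geq1$. A section of a subbundle has the same zero scheme as its image, so (2) follows from Lemma \ref{virtual}.

For (3), recall that $V$ and $V'$ are globally generated. By \eqref{VG}, on each component their degrees add up to $b\deg f^*G$, which is at most $\deg\omega_{\log}$. So we may also take $F=f^*V$ or $F=f^*V'$. This defines $\cQ_V$ and $\cQ_{V'}$ as quotients of globally generated bundles. The last sequence comes from applying $R^1\pi_*(\,\cdot\,(-\mathbf x))$ to \eqref{VG}.
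\end{proof}

The bundle $\cQ$ is generated by $\bigoplus_{i\in\mathcal I}H^0(\PP,\cO(1))$, so it defines a map from $U$ to a Grassmannian. By taking the closure of a graph, choose a projective compactification $W$ of $U$ to which this map and all the maps $\iota\circ\ev_i$ extend. In case (M), arrange also that $\theta(\tau)$ extends to a map $W\to\PP^1$. We keep the name $\cQ$ for the extended bundle, and write $h_i$ for the pullback of the hyperplane class under $\iota\circ\ev_i$.

Let $W_0$ be the closure in $W$ of the cycle $[U\cap\widetilde\cW_0]$. The sections $\ev_i^*F_l$ extend to $W$. As $\widetilde Z$ is proper, Lemma \ref{evaluation}(2) shows that it is open and closed in their zero scheme on $W_0$.

\section{Estimates}\label{estimates section}

This section contains four estimates. The first three hold on any projective variety. Their purpose is to replace each factor in the formula of Lemma \ref{virtual} by classes that are defined on all of $W$ and are positive there. The fourth bounds the intersection numbers of these classes.

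For a vector bundle $\mathcal F$, define classes $\sigma_l(\mathcal F)$ by
\[c(\mathcal F)^{-1}=\sum_l(-1)^l\sigma_l(\mathcal F).\]
Let $\PP(\mathcal F)$ be the bundle of one dimensional quotients of $\mathcal F$, with tautological class $\xi$. Then $\sigma_l(\mathcal F)$ is the pushforward of $\xi^{\operatorname{rk}\mathcal F-1+l}$. Call a product of classes $\sigma_l(\mathcal F)$ \emph{positive} if all the bundles $\mathcal F$ are globally generated. For example, a monomial in the $h_i$ is positive. Call a cycle class effective if an effective cycle represents it.

\begin{lemma}\label{positive}
On a projective scheme, the cap product of a positive class with an effective class is effective. If $0\to\mathcal F_1\to\mathcal F\to\mathcal F_2\to0$ is an exact sequence of globally generated bundles, $T$ is an effective cycle and $\mu$ is positive, then
\[0\le\int_T\mu\,\sigma_l(\mathcal F_1)\le\int_T\mu\,\sigma_l(\mathcal F).\]
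\end{lemma}

\begin{proof}
If $\mathcal F$ is globally generated, then so is $\xi$. Intersecting with general members of its linear system proves the first statement. The second follows from the first and the identity $\sigma_l(\mathcal F)=\sum_a\sigma_{l-a}(\mathcal F_1)\sigma_a(\mathcal F_2)$.
\end{proof}

\begin{lemma}\label{vogel}
Let $W_0$ be an effective cycle of pure dimension on a projective scheme $W$. For $a$ in a finite set $\mathcal J$, let $\mathcal L_a$ be a globally generated line bundle with first Chern class $\lambda_a$, and let $v_a$ be a section of $\mathcal L_a$. Let $Z_0$ be the zero scheme of the $v_a$. Then for $I\subset\mathcal J$ there are effective cycles $T_I$ on $Z_0$, of dimension $\dim W_0-|I|$, so that
\[s(Z_0,W_0)=\sum_I\prod_{a\in I}(1+\lambda_a)^{-1}\cap[T_I]\]
in the Chow group of $Z_0$, and so that for every positive class $\mu$ on $W$,
\[\int_{T_I}\mu\le\int_{W_0}\mu\prod_{a\in I}\lambda_a .\]
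\end{lemma}

\begin{proof}
The Segre class of $Z_0$ in $W_0$ is the Segre class of its normal cone $\mathcal C$, which is a cycle of cones in $\mathcal L=\bigoplus\mathcal L_a$. Denote the fibre coordinates of $\mathcal L$ by $\eta_a$.

Let $B\subset\mathcal L$ be an irreducible cone on which $\eta_a$ is not identically zero, and let $B'$ be the divisor of $\eta_a$ on $B$. On the projective completion of $B$, the divisor of $\eta_a$ is the projective completion of $B'$, and its class is $\lambda_a$ plus the tautological class. As $B$ has fibres of positive dimension, the definition of the Segre class gives
\begin{equation}\label{cut}
s(B')=(1+\lambda_a)\cap s(B).
\end{equation}

Now go through the elements of $\mathcal J$ in order, starting with the cycle $\mathcal C$ and the label $I=\emptyset$. At step $a$, keep each irreducible component on which $\eta_a$ vanishes. Replace every other component $B$ by $B'$, and add $a$ to its label. At the end we have cycles $T_I$ in the zero section. The formula for the Segre class follows from \eqref{cut}.

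To prove the inequality, compactify each $\mathcal L_a$ to a $\PP^1$-bundle, and let $\overline{\mathcal L}$ be the fibre product of these over $W$. Let $g_a$ be the class of the divisor $\eta_a=0$ in $\overline{\mathcal L}$. Its line bundle is a quotient of $\cO\oplus\mathcal L_a$, so it is globally generated.

Let $\Gamma\subset\overline{\mathcal L}$ be the graph of $(v_a)$ over $W_0$. The limit of the graphs of $t\cdot(v_a)$ as $t\to\infty$ is an effective cycle rationally equivalent to $\Gamma$. Its restriction to $\mathcal L$ is $\mathcal C$ \cite[Remark 5.1.1]{Fulton}. So $[\Gamma]-[\overline{\mathcal C}]$ is effective. At each cutting step, $g_a\cap[\overline B]-[\overline{B'}]$ is effective. By induction and Lemma \ref{positive}, the class
\[\prod_{a\in I}g_a\cap[\Gamma]-[T_I]\]
is effective. Integrate $\mu$ over it, and note that $g_a$ restricts to $\lambda_a$ on $\Gamma$.
\end{proof}

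\begin{lemma}\label{forms}
Fix finitely many cohomology classes, not necessarily homogeneous, on compact complex submanifolds of $\PP$. There is a constant $K$ with the following property. Let $\beta_1,\dots,\beta_N$ be chosen from these classes, and let $T$ be an effective cycle of dimension $a$ on a projective scheme. Suppose that $\ev_i$ maps the support of $T$ to the submanifold carrying $\beta_i$. Then
\[\left|\int_T\prod_i\ev_i^*\beta_i\right|\le K^N\sum_\mu\int_T\mu,\]
where $\mu$ runs over the monomials of degree $a$ in the pullbacks $h_i$ of the hyperplane class.
\end{lemma}

\begin{proof}
Represent the classes by smooth closed forms. Let $\omega$ be the sum of the Fubini--Study forms on the product of the $N$ submanifolds. At any point, choose a unitary coframe in each factor, and expand the product of our forms as $\sum b_{IJ}\,dz_I\wedge d\bar z_J$. Then $\sum|b_{IJ}|\le K^N$.

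On a complex $a$-plane, only terms with $|I|=|J|=a$ contribute. Each such $dz_I\wedge d\bar z_J$ has absolute value at most $2^a\omega^a/a!$, and we may assume $a\le N\dim\PP$. So the left hand side is at most $K^N\int_T\omega^a/a!$. Finally, $\omega^a/a!$ represents a sum of the monomials $\mu$ with coefficients at most $1$.
\end{proof}

We now return to the variety $W$ of section \ref{marking section}.

\begin{lemma}\label{bezout}
For every monomial $\mu$ in the $h_i$ and every $l\geq0$,
\[\int_{W_0}\mu\,\sigma_l(\cQ^{\oplus b})\le K^m\,m^{\,n+\kappa d}.\]
\end{lemma}

\begin{proof}
In case (L), $W_0=W$. In case (M), \eqref{theta} shows that $W_0$ is at most the fibre of $\theta(\tau):W\to\PP^1$ over $0$. By Lemma \ref{positive}, we may then replace $W_0$ by the class of a general fibre.

It therefore suffices to bound a top intersection number on $\PP(\cQ^{\oplus b})$. Its factors are the classes $h_i$, the class $\xi$ and, in case (M), the fibre class. Each has a base point free linear system, coming respectively from the linear forms on $\PP$, from the generating sections of $\cQ^{\oplus b}$, and from $\PP^1$. By Bertini's theorem, general members of these systems meet transversally in finitely many points, all lying in any given smooth dense open set. We shall count these points over $W^\circ$.

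By Proposition \ref{ambient}(3), $W^\circ$ is an open subset of the solutions of the equations
\begin{equation}\label{roots}
\ell_a(u_0(x_i))=0,
\end{equation}
where there is one equation for each new marked point $x_i$. Over $W^\circ$, sections of $\varphi^*G(-o)$ are polynomials in $\zeta$ of degree at most $e-\deg o$, where $e=\deg\varphi^*G\le\lambda d$. A point of $\PP(\cQ^{\oplus b})$ is then a nonzero array $(\eta_{il})$, for $i\in\mathcal I$ and $l\le b$, taken up to scale, which satisfies
\begin{equation}\label{annihilate}
\sum_{i\in\mathcal I}\eta_{il}\,x_i^{\,s}=0\qquad\text{for all }l\text{ and }0\le s\le e-\deg o .
\end{equation}
Remove the scaling by imposing one general affine linear equation on $\eta$.

Write $\iota(x_i)$ for the vector obtained by substituting $u_j(x_i)$ and $y_j(x_i)$ into the polynomials defining $\iota$. Members of our three kinds of linear system have equations
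\begin{equation}\label{members}
\Lambda(\iota(x_i))=0,\qquad\sum_{i,l}\eta_{il}\,\Lambda_{il}(\iota(x_i))=0,\qquad\tau=\text{constant},
\end{equation}
where $\Lambda$ and the $\Lambda_{il}$ are linear forms. The points that we must count are isolated solutions of a system of equations of the types \eqref{roots}, \eqref{annihilate} and \eqref{members}, together with the normalization of $\eta$.

Divide the variables into two groups. The first consists of the positions $x_i$ that have not been fixed and, in case (M), of $\tau$. It has $a\le n+\kappa d$ members. The second consists of the coefficients of the $u_j$, the $\eta_{il}$ and, in case (L), the $\tau_j$. It has $a'\le Km$ members.

Recall that $d_j\le\lambda d$, and that $r_j\le p_j+q_j+d$ in case (M). The formulas of Proposition \ref{ambient}(3) then show that each $u_j(x_i)$ and $y_j(x_i)$ has degree at most $Km$ in the first group, and at most $1$ in the second. So every equation has degree at most $Km$ in the first group, and at most $K$ in the second.

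A linear section of a projective variety has no more isolated points than the degree of the variety \cite[Section 12.3]{Fulton}. Apply this to $\PP^a\times\PP^{a'}$, embedded by $\cO(Km,K)$. The number of isolated solutions is at most
\[\binom{a+a'}{a}(Km)^aK^{a'},\]
which has the required form.
\end{proof}

\section{Convergence}\label{convergence section}

We can now prove the main estimate. It bounds the contributions of the connected components of $Z$ in absolute value. So it applies to any way of dividing curves into classes, and it will allow us to pass from a degeneration to a compactification of its total space.

\begin{thm}\label{bound}
Let $X$ be a smooth complex projective variety with a simple normal crossing divisor $D$. Fix a finite set of homogeneous cohomology classes on the closed strata of $(X,D)$. There is a constant $K$ so that the following hold, where $Z'$ runs over the connected components of the moduli stack $Z$ of curves of degree $d$.
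\begin{description}
\item[(M)] For all $p,q,r,z$ and $d$,
\[\sum_{Z'}\big|\deg[Z']^{\vir}\big|\le K^{\,1+d+|p|+|q|}.\]
In particular, \eqref{main} holds.
\item[(L)] For all $n\ge3$, all contact orders, all $d$, and all $\gamma_1,\dots,\gamma_n$ in the given set,
\[\sum_{Z'}\left|\int_{[Z']^{\vir}}\prod_i\ev_i^*\gamma_i\right|\le K^{\,n+d}\,n!\,.\]
\end{description}
\end{thm}

\begin{proof}
Put $\gamma_i=1$ for the new marked points, and for all marked points in case (M). Let $\beta_i=\gamma_i\,c(V)$ for $i\in\mathcal I$. These classes belong to a fixed finite set. We need only consider components $Z'$ for which $\prod\ev_i^*\gamma_i$ has the degree matching the virtual dimension.

Apply Lemma \ref{vogel} on $W$ to the sections $\ev_i^*F_l$. The index set is $\mathcal J=\mathcal I\times\{1,\dots,b\}$, and $\lambda_{(i,l)}=h_i$. The scheme $\rho^{-1}Z'$ is open and closed in the zero scheme of these sections on $W_0$. Let $T_I(Z')$ be the part of $T_I$ which it supports.

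Lemma \ref{evaluation}(3) gives $c(\rho^*E)=c(\cQ_V)^{-1}\prod_i\ev_i^*c(V)$. Combining this with Lemma \ref{virtual} and equation \eqref{push}, we obtain
\begin{equation}\label{expansion}
(d!)^\kappa\int_{[Z']^{\vir}}\prod_i\ev_i^*\gamma_i
=\sum_{I\subset\mathcal J}\int_{T_I(Z')}c(\cQ_V)^{-1}\prod_{a\in I}(1+\lambda_a)^{-1}\prod_{i\in\mathcal I}\ev_i^*\beta_i .
\end{equation}
Expand the inverses. Both $|\mathcal J|$ and $\dim W$ are at most $Km$. So the right hand side is a sum of at most $K^m$ terms of the form
\[\pm\int_{T_I(Z')}\mu\,\sigma_l(\cQ_V)\prod_i\ev_i^*\beta_i,\]
where $\mu$ is a monomial in the $h_i$. The list of triples $(I,l,\mu)$ which occur may be taken to be the same for all $Z'$.

Fix one triple. By Lemma \ref{positive}, $\mu\,\sigma_l(\cQ_V)\cap[T_I(Z')]$ is represented by an effective cycle on $\rho^{-1}Z'$. Apply Lemma \ref{forms} to this cycle. Then apply Lemma \ref{positive} to the second exact sequence of Lemma \ref{evaluation}(3). The absolute value of our term is at most
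\[K^m\sum_{\mu'}\int_{T_I(Z')}\mu\mu'\,\sigma_l(\cQ_V)\ \le\ K^m\sum_{\mu'}\int_{T_I(Z')}\mu\mu'\,\sigma_l(\cQ^{\oplus b}),\]
where $\mu'$ runs over at most $K^m$ monomials in the $h_i$.

The integrand on the right is a positive class on all of $W$. We may therefore sum over $Z'$, and use Lemmas \ref{vogel} and \ref{bezout}:
\[\sum_{Z'}\int_{T_I(Z')}\mu\mu'\,\sigma_l(\cQ^{\oplus b})
\le\int_{W_0}\mu\mu'\,\sigma_l(\cQ^{\oplus b})\prod_{a\in I}\lambda_a
\le K^m\,m^{\,n+\kappa d}.\]
Returning to \eqref{expansion}, we find that the sum in the theorem is at most
\[K^m\,m^n\left(\frac{m^d}{d!}\right)^{\kappa}\le K^m\,n!\,\exp\big((\kappa+1)m\big).\]
Here we used $m^a\le a!\exp(m)$. In case (L) we have $m=n+d$. In case (M) we have $n=3$ and $m=3+d+|p|+|q|$. This proves both statements.
\end{proof}

\begin{cor}\label{potential}
The genus zero logarithmic Gromov--Witten potential of $(X,D)$ converges. More precisely, let the $\gamma_i$ run over bases of the cohomology of the strata. Then for some $\epsilon>0$,
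\[\sum_{n\ge3}\ \sum_{A}\ \sum_{c,\gamma}\frac{\epsilon^{\,n+H\cdot A}}{n!}\,\big|\langle\gamma_1,\dots,\gamma_n\rangle_{A,c}\big|<\infty .\]
\end{cor}

\begin{proof}
For given $n$ and $d$, there are at most $K^n$ choices of the $\gamma_i$. By \eqref{balance} and \eqref{lambda}, we have $\sum_ic_{ij}\le\lambda d$. So there are at most $2^{k(n+\lambda d)}$ choices of contact orders. Now apply Theorem \ref{bound}.
\end{proof}

\

To state the application to mirror symmetry, we recall the setting of \cite[Section 1]{GS}. Let $X$ be smooth, and let $D$ be a simple normal crossing divisor so that all intersections of the $D_j$ are connected. Assume one of the following.
\begin{itemize}
\item In the \emph{absolute case}, $X$ is projective.
\item In the \emph{relative case}, there is a projective log smooth morphism $g$ from $X$ to a smooth affine curve with one marked point $0$, and $D$ contains $g^{-1}(0)$. Only curves contracted by $g$ are considered.
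\end{itemize}
Assume also that $(X,D)$ is log Calabi--Yau, in the sense that $K_X+D$ is numerically equivalent to $\sum a_jD_j$ for some rational numbers $a_j\ge0$. Let $B\subset\NN^k$ be the set of $p$ so that $\bigcap_{p_j>0}D_j$ is nonempty, and so that $p_j=0$ whenever $a_j>0$.

Choose a finitely generated saturated monoid $Q$ of numerical curve classes, which contains all effective classes and has no nonzero invertible element. Let $\mathfrak m\subset\CC[Q]$ be the maximal monomial ideal.

\begin{thm}[Gross and Siebert \cite{GS}]\label{GStheorem}
For every $l$, formula \eqref{product} with $p,q,r\in B$ makes $\bigoplus_{p\in B}(\CC[Q]/\mathfrak m^l)\,\vartheta_p$ a commutative and associative algebra with unit $\vartheta_0$. Modulo $\mathfrak m$, the product $\vartheta_p\vartheta_q$ is $\vartheta_{p+q}$ if $p+q\in B$, and is zero otherwise.
\end{thm}

Let $\mathcal S$ be the complex analytic space associated with $\Spec\CC[Q]$. Let $0\in\mathcal S$ be the point defined by $\mathfrak m$, and let $\cO_0$ be the ring of germs of holomorphic functions at $0$.

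\begin{thm}\label{mirror}
In either the absolute or the relative case, the following hold.
\begin{enumerate}
\item There is a neighbourhood of $0\in\mathcal S$ on which all the series
\[\sum_{A\in Q}N^A_{pqr}\,t^A\qquad(p,q,r\in B)\]
converge absolutely and uniformly.
\item Suppose that there are positive integers $w_j$ so that $\sum w_jD_j$ has nonnegative degree on all curves considered. Then \eqref{product} makes
\[R=\bigoplus_{p\in B}\cO_0\,\vartheta_p\]
a flat, finitely presented $\cO_0$-algebra. Its reductions modulo the powers of $\mathfrak m$ are the algebras of Theorem \ref{GStheorem}.
\item Suppose that we are in the relative case, and that $D$ is the support of $g^{-1}(0)$. Then (2) applies, and $R$ is graded. There is a flat projective morphism of complex analytic spaces, over a neighbourhood of $0\in\mathcal S$, whose formal completion along the fibre over $0$ is the Gross--Siebert mirror family.
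\end{enumerate}
\end{thm}

\begin{proof}
We first check that \eqref{main} holds in the relative case. By resolution of singularities, $X$ has a smooth projective compactification $\overline X$ so that $g$ extends to a map to a complete curve, and so that the closures of the $D_j$ are smooth with normal crossings. A connected curve which passes through $z\in X$ and is contracted by the extension of $g$ lies in $X$. Being contracted is an open and closed condition, and so is lying in a given class. So the moduli stack defining $N^A_{pqr}$ is a union of connected components of a stack $Z$ for $\overline X$, with the same obstruction theory. Theorem \ref{bound} for $\overline X$ now gives \eqref{main}.

Choose an additive function $A\mapsto|A|$ from $Q$ to $\NN$ which is positive away from $0$. As $Q$ is finitely generated, $H\cdot A\le K|A|$, and the number of $A$ with $|A|=v$ grows at most polynomially in $v$. For the same reason, the set on which $|t^A|\le\epsilon^{|A|}$ for all $A$ is a neighbourhood of $0\in\mathcal S$. On this set, \eqref{main} bounds the series in (1) term by term by
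\[K^{1+|p|+|q|}\sum_A(K\epsilon)^{|A|}.\]
This converges for a choice of $\epsilon$ which is independent of $p$, $q$ and $r$. This proves (1).

For (2), put $w(p)=\sum w_jp_j$. If $N^A_{pqr}\ne0$, then \eqref{balance} gives
\begin{equation}\label{weight}
w(r)=w(p)+w(q)-\sum_jw_j\,D_j\cdot A\le w(p)+w(q).
\end{equation}
So only finitely many $r$ occur in $\vartheta_p\vartheta_q$, and (1) shows that the product is defined on $R$. The algebra axioms hold modulo every power of $\mathfrak m$ by Theorem \ref{GStheorem}. They therefore hold in $R$, by Krull's intersection theorem. The algebra $R$ is flat because it is free.

Let $R_{\le v}$ be the span of the $\vartheta_p$ with $w(p)\le v$. It is a free module of finite rank. Let $e_1,\dots,e_k$ be the standard basis of $\NN^k$. For $p\in B$, the monomial $\prod_{p_j>0}\vartheta_{e_j}^{\,p_j}$ lies in $R_{\le w(p)}$ by \eqref{weight}. By Theorem \ref{GStheorem}, it is congruent to $\vartheta_p$ modulo $\mathfrak m$. Nakayama's lemma shows that the monomials with $w(p)\le v$ generate $R_{\le v}$. Hence the $\vartheta_{e_j}$ with $e_j\in B$ generate $R$. As $\cO_0$ is noetherian, $R$ is finitely presented.

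For (3), write $g^{-1}(0)=\sum w_jD_j$. This divisor has degree zero on contracted curves. So equality holds in \eqref{weight}, and $w$ grades $R$. The scheme $\Proj R$ is flat and projective over $\cO_0$. By definition, the Gross--Siebert mirror family is its base change to the completion of $\cO_0$.

Embed $\Proj R$ in a projective space over $\cO_0$. It is defined there by finitely many forms, whose coefficients are holomorphic near $0$. These forms define a projective morphism of analytic spaces over a neighbourhood of $0\in\mathcal S$, with the required completion. This morphism is flat along the fibre over $0$, because it is flat over each $\cO_0/\mathfrak m^l$. Its flat locus is open \cite{Frisch} and it is proper. So it is flat over a smaller neighbourhood.
\end{proof}

\begin{remark}\label{general}
Without the hypothesis of (2), we still obtain a ring of convergent series. Consider the formal sums $\sum b_{A,p}\,t^A\vartheta_p$ for which there is some $L$ with $|b_{A,p}|\le L^{1+|A|+|p|}$. By \eqref{balance}, a term contributing to the coefficient of $t^A\vartheta_r$ in a product of two such sums has $|p|+|q|\le|r|+K|A|$. So the number of such terms is polynomial in $|A|+|r|$, and by \eqref{main} each is at most exponential in $1+|A|+|r|$. These sums are therefore closed under multiplication.
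\end{remark}

\end{document}
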